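\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ent}{Ent}

\begin{document}
\parindent0pt
\parskip4pt

\title{Projections of Kleinian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if a Kleinian group has critical exponent greater than $1$, then \textbf{every} orthogonal projection, \textbf{every} radial projection and \textbf{every} pinned distance set of its limit set contains an interval. The same holds for the image under any $C^1$ function without critical points, and the interval survives $C^1$ perturbations of the function. No randomness, genericity or thickness is assumed, and the threshold $1$ is sharp.
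\end{abstract}

\maketitle

\section{Introduction}

Rams and Simon \cite{RS} found a Cantor dust that gives shade wherever the sun stands. Almost surely, a nonempty homogeneous fractal percolation of dimension above $1$ has an interval in each of its orthogonal projections, radial projections and pinned distance sets. That set is produced by infinitely many coin tosses. We prove the same statement, with the same threshold, for a classical family of deterministic sets: the limit sets of Kleinian groups.

By Marstrand's theorem, almost every projection of a planar set of dimension greater than $1$ has positive length. For general sets there is no hope of intervals: some sets of full area have no interval in any projection, see \cite{Mat}. For dynamically defined sets intervals are expected, as in the Palis conjecture. Moreira and Yoccoz \cite{MY} obtained them for products of regular Cantor sets, after a generic perturbation.

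Most results about \emph{all} projections of a \emph{given} set concern dimension. This was treated by Hochman and Shmerkin \cite{HS} for self-similar sets with dense rotations, and by Bruce and Jin \cite{BJin} for self-conformal sets. Rapaport \cite{Ra} showed that dense rotations do not prevent singular projections. Recently Jin and Sahlsten \cite{JS1,JS2} proved that all projections have positive measure for classes of self-similar sets, and Algom, Rodriguez Hertz and Wang \cite{ARW} gave a criterion for smoothness of a given projection of a self-similar measure in dimension at least three. For Kleinian groups, typical projections of Patterson--Sullivan measures and the role of the threshold $1$ were studied by Mohammadi and Oh \cite{MO} and by Dufloux \cite{Du}.

\textbf{The main consequence} of our result is that the limit set of every Schottky group of dimension greater than $1$, though totally disconnected, has an interval in every one of its projections. As far as we know, this is new even for almost every direction.

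The proof increases the dimension of a measure on the space of circles by repeated use of Bourgain's projection theorem. This strategy comes from effective equidistribution \cite{BFLM,LM,BH}. In particular, our treatment of anisotropic boxes is a version of the multislicing method of B\'enard and He \cite{BH}. Two additional difficulties arise here. The moves available to a circle depend on the circle, and there may be none. Also, there is no arithmetic assumption to keep orbits apart.

\textbf{Plan of the paper.} Section 2 states the results, and Section 3 describes the action of the group on circles. Section 4 analyses one step of renormalization and Section 5 iterates it. Section 6 passes from circles to $C^1$ curves and proves the theorems.

\section{Notation and results}

\subsection{Kleinian groups}

A Kleinian group is a discrete subgroup $\Gamma$ of ${\rm PSL}_2(\mathbb C)$. It acts on $\mathbb H^3$ and on $S^2=\mathbb C\cup\{\infty\}$. Fix $o\in\mathbb H^3$ and put $\|g\|=e^{d(o,go)}$. The limit set $\Lambda\subset S^2$ is the set of accumulation points of $\Gamma o$, and the critical exponent is
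\[
\delta(\Gamma)=\inf\Big\{s>0:\sum_{g\in\Gamma}\|g\|^{-s}<\infty\Big\}.
\]
For geometrically finite groups, Schottky groups among them, $\delta(\Gamma)=\dim_{\rm H}\Lambda$ whenever $\Gamma$ is non-elementary \cite{Su}. A group with $\delta(\Gamma)>1$ is always non-elementary.

\subsection{Projections}

We use the notation of \cite{RS}. The orthogonal projection in direction $\alpha$ is ${\rm proj}_\alpha$. For $t\in\mathbb C$, the radial projection is ${\rm Proj}_t(z)=\arg(z-t)$ and the co-radial projection is ${\rm CProj}_t(z)=|z-t|$. Each map is applied to the part of $\Lambda$ on which it is defined.

\subsection{Results}

\begin{theorem}\label{thm:proj}
Let $\Gamma$ be a Kleinian group with $\delta(\Gamma)>1$. Then ${\rm proj}_\alpha(\Lambda)$, ${\rm Proj}_t(\Lambda)$ and ${\rm CProj}_t(\Lambda)$ contain intervals for all $\alpha$ and all $t\in\mathbb C$.
\end{theorem}

Circles bound geodesic planes, so the next result can also be read as a statement about planes in the hyperbolic orbifold $\Gamma\backslash\mathbb H^3$.

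\begin{theorem}\label{thm:circles}
If $\delta(\Gamma)>1$, then the set of circles that meet $\Lambda$ is the closure of its interior.
\end{theorem}

Both are special cases of a stable intersection theorem.

\begin{theorem}\label{thm:main}
Let $\delta(\Gamma)>1$. Let $V\subset S^2$ be a closed disc whose interior meets $\Lambda$, and let $\Phi:V\to\R$ be a $C^1$ function without critical points. Then there is $t\in\R$ such that $t\in\Psi(\Lambda\cap V)$ for all $\Psi$ in a $C^1$ neighbourhood of $\Phi$.
\end{theorem}

The threshold is sharp. If $\Gamma$ is geometrically finite and $\delta(\Gamma)<1$, all these images have length zero. A Fuchsian lattice has $\delta(\Gamma)=1$, and one distance set of its limit circle is a point. Besides Schottky groups, the theorems apply for example to the group generated by $z+k$, $z+ik$ and $-1/z$, for any $k\geq3$. Its limit set is a Cantor set, and its rank two cusp forces $\delta(\Gamma)>1$ \cite{Be}.

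From now on $\delta(\Gamma)>1$. Constants implied by $\lesssim$ and $\asymp$ may depend on $\Gamma$ and on parameters already fixed, but never on the scale $R$.

\section{Conformal self-similarity}

\subsection{The space of circles}

M\"obius maps act linearly on $\R^4$, preserving $\langle x,y\rangle=-x_0y_0+x_1y_1+x_2y_2+x_3y_3$. We take $o=(1,0,0,0)$. Then $\|g\|=\|g^{-1}\|$ is the operator norm for the Euclidean norm $|\cdot|$. For $\xi\in S^2$ let $e_\xi=(1,\xi)$. The space of oriented circles is the three-dimensional manifold
\[
X=\{q\in\R^4:\langle q,q\rangle=1\}.
\]
We write $q(\xi)=\langle q,e_\xi\rangle$. The circle of $q$ is $C_q=\{\xi:q(\xi)=0\}$, and $|q(\xi)|\asymp\dist(\xi,C_q)$ for bounded $q$. The space $X$ carries a smooth invariant measure $dq$. Let $\cC$ be the closed set of those $q$ for which $C_q$ meets $\Lambda$.

Let $z_g\in S^2$ be the direction of $g^{-1}o$ seen from $o$. Let $J_g$ be the reciprocal of the spherical derivative of $g$. Then
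\begin{equation}\label{eq:J}
\begin{gathered}
ge_\xi=J_g(\xi)e_{g\xi},\qquad q(\xi)=J_g(\xi)\,(gq)(g\xi),\\
J_g(\xi)\asymp\|g\|^{-1}+\|g\|\,|\xi-z_g|^2.
\end{gathered}
\end{equation}
The singular values of $g$ are $\|g\|,1,1,\|g\|^{-1}$, and $e_{z_g}$ is the contracted vector. Hence
\begin{equation}\label{eq:sing}
|gv|\asymp\|g\|\,|\langle v,e_z\rangle|+\dist(v,\R e_z)+\|g\|^{-1}|v|
\end{equation}
for $z=z_g$. The right side changes by a bounded factor when $z$ moves by $O(1/\|g\|)$, so \eqref{eq:sing} holds for such $z$ as well. For $q\in X$ we have $\dist(q,\R e_z)^2\leq1+C|q|\,|q(z)|$. Therefore
\begin{equation}\label{eq:bounded}
|gq|\lesssim1\quad\text{if }|z-z_g|\lesssim\|g\|^{-1},\ |q(z)|\lesssim\|g\|^{-1}\text{ and }|q|\leq\|g\|.
\end{equation}

\subsection{A semigroup}

The next lemma is a two-sided form of a construction of Bishop and Jones \cite{BJ}.

\begin{lemma}\label{lem:semi}
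There are $s\in(1,2)$, compact sets $\Lambda^\pm\subset\Lambda$ with Ahlfors $s$-regular probability measures $\mu^\pm$, a semigroup $\cS\subset\Gamma$ and a constant $C_0$ with the following properties. Put $\cS_R=\{\gamma\in\cS:R\leq\|\gamma\|<C_0R\}$, where $R$ is large.
\begin{itemize}
\item[i)] The sets $\gamma^{-1}\Lambda^+$, $\gamma\in\cS_R$, lie in $\Lambda^+$ and cover it with bounded overlap. The set $\gamma^{-1}\Lambda^+$ is within $O(1/R)$ of $z_\gamma$, and $\mu^+(\gamma^{-1}E)\asymp R^{-s}\mu^+(E)$ for Borel $E\subset\Lambda^+$.
\item[ii)] The same holds for $\gamma\Lambda^-$, $z_{\gamma^{-1}}$ and $\mu^-$.
\item[iii)] $\|\gamma\gamma'\|\asymp\|\gamma\|\|\gamma'\|$ for $\gamma,\gamma'\in\cS$.
\end{itemize}
\end{lemma}

\begin{proof}
Fix $1<s'<\delta(\Gamma)$. For arbitrarily large $N$ there are at least $N^{s'}$ elements $g$ with $\|g\|\asymp N$. Take $g_1,g_2\in\Gamma$ without a common fixed point. For large $N$, at least one element $a\in\{g,g_1g,g_2g\}$ has $z_a$ and $z_{a^{-1}}$ a fixed distance apart. By pigeonholing, there are discs $B^\pm$, of size and mutual distance $\asymp1$, and $\gtrsim N^{s'}$ elements $a$ of norm $\asymp N$ with $z_a\in\frac12B^+$ and $z_{a^{-1}}\in\frac12B^-$.

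By \eqref{eq:J}, $a^{-1}$ maps $S^2\setminus B^-$ into $B(z_a,C/N)\subset B^+$ with derivative $\asymp1/N$. The symmetric statement holds for $a$. By discreteness, a ball of radius $1/N$ contains $z_a$, or $z_{a^{-1}}$, for only boundedly many $a$. So we can keep a fixed proportion of the elements in such a way that the discs $a^{-1}B^+$ are disjoint and the discs $aB^-$ are disjoint. Let $\cS$ be the semigroup they generate, and let $\Lambda^\pm$ be the attractors of the two conformal iterated function systems.

For $\gamma\in\cS$ the map $\gamma^{-1}$ contracts outside $B^-$, so $z_{\gamma^{-1}}\in B^-$. Thus its derivative on $B^+$ is $\asymp1/\|\gamma\|$, and so is the derivative of $\gamma$ on $B^-$. This gives iii) and shows that the attractors have the same dimension $s$. For large $N$ we have $s>1$. The rest follows from \eqref{eq:J} and the standard properties of the conformal measure of a strongly separated system \cite{MU}.
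\end{proof}

We put $\kappa=s-1\in(0,1)$ and
\[
N(q)=\{\gamma\in\cS_R:|(\gamma q)(\zeta)|\leq1\text{ for some }\zeta\in\Lambda^+\}.
\]
By \eqref{eq:J} and \eqref{eq:bounded} there is $C_1\geq2$ such that $|\gamma q|\leq C_1/2$ whenever $\gamma\in N(q)$ and $|q|\leq R$. Let $U_j=\{q\in X:|q|\leq jC_1\}$.

\subsection{Pencils}

If $q(\xi)=0$, then $\{q+te_\xi:t\in\R\}\subset X$ consists of the oriented circles tangent to $C_q$ at $\xi$. We call it a \textbf{pencil} at $\xi$. The following fact is known, see \cite{GR}. We include the short proof.

\begin{lemma}\label{lem:pencil}
The $\Gamma$-orbit of any pencil at a point of $\Lambda$ is dense in $\cC$.
\end{lemma}

\begin{proof}
It suffices to show that $\Gamma$ acts minimally on the tangent directions at points of $\Lambda$. Let $Z$ be a minimal set. It projects onto $\Lambda$. Rotation of directions commutes with $\Gamma$, so the fibres of $Z$ are orbits of the closed group of rotations preserving $Z$. If this group is the whole circle, we are done.

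Otherwise $Z$ is a continuous invariant field of angles $\vartheta(z)$ modulo $2\pi/k$, for some $k$. Choose a coordinate in which some element of $\Gamma$ is $z\mapsto\lambda z$ with $|\lambda|<1$. Invariance at $0$ gives $\arg\lambda\equiv0$. Hence $\vartheta(z)\equiv\vartheta(\lambda^nz)\to\vartheta(0)$, and $\vartheta$ is constant. The same argument in the coordinate $1/z$ shows that $\vartheta(z)-2\arg z$ is constant. So $\Lambda$ lies on finitely many lines, contrary to $s>1$.
\end{proof}

\section{One step of renormalization}

\subsection{Ideas}

This subsection is only a guide to the proof. Suppose that circles missing $\Lambda$ are dense. Then finitely many of them carry a measure that looks three-dimensional down to a small scale. A typical circle $q$ has about $R^\kappa$ children $\gamma q$, $\gamma\in N(q)$, and they also miss $\Lambda$. It has about as many parents. So passing to children costs no entropy through collisions.

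Each $\gamma$ stretches one direction in $X$ by $R$ and contracts another by $R$. These directions vary with $\gamma$. By projection theorems, this moves entropy from fine scales to coarse scales until the coarse scales are full. A supply of entropy at very fine scales therefore improves the measure.

That supply cannot come for free, because an orbit $\Gamma q$ can be discrete and yet very dense. We obtain it from the assumption that our circles miss $\Lambda$, which prevents them from returning near themselves indefinitely. The process then never stops, whereas a circle missing $\Lambda$ has only finitely many descendants.

\subsection{Slices of typical circles}

Write $q=(q_0,\vec q\,)$ and $q(\xi)=|\vec q\,|(u\cdot\xi-t)$, where $u\in S^2$ and $|t|<1$. Define
\[
f_S^\pm(q)=S\int\big(1-S|u\cdot\xi-t|\big)_+\,d\mu^\pm(\xi).
\]
This function is at most $S$ and is $O(S^2)$-Lipschitz on $U_3$. It is the projection of $\mu^\pm$ in direction $u$, smoothed at scale $1/S$. The integral $\int_{S^2}\int_\R|\widehat{\mu^\pm}(xu)|^2|x|^{\kappa/2}\,dx\,du$ is a multiple of the $(1+\kappa/2)$-energy of $\mu^\pm$, so it is finite. Hence, for some $p>2$,
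\begin{equation}\label{eq:sob}
\|f^\pm_S-f^\pm_{S'}\|_{L^2(U_3)}\lesssim S^{-\kappa/4}\quad(1\leq S\leq S'),\qquad\|f_S^\pm\|_{L^p(U_3)}\lesssim1.
\end{equation}
The first bound follows from Plancherel's theorem. The second follows by interpolating it with $\|f^\pm_S-f^\pm_{2S}\|_\infty\lesssim S$ and summing over dyadic scales.

Let $R$ be a large power of $2$. We use the weights
\[
F=F_R=f_R^++R^{-1},\qquad G=G_R=f_R^-+1
\]
and the measure $dm=FG\,dq$ on $U_3$. The weights vary by a bounded factor on balls of radius $R^{-3}$. By H\"older's inequality, $m(E)\lesssim|E|^{1-2/p}$.

For a suitable constant $C$ and all $q\in U_3$,
\begin{align}
\sum_{\gamma\in N(q)}F(\gamma q)&\gtrsim R^\kappa f^+_{CR^2}(q),\label{eq:forward}\\
\sum_{\gamma\in\cS_R,\ \gamma^{-1}q\in U_3}G(\gamma^{-1}q)&\lesssim R^\kappa\big(f^-_{R/C}(q)+f^-_{R^2/C}(q)\big).\label{eq:backward}
\end{align}
For \eqref{eq:forward}, split $\mu^+\{\xi:|q(\xi)|\leq|\vec q\,|/(CR^2)\}$ among the sets $\gamma^{-1}\Lambda^+$. By \eqref{eq:J}, the part belonging to $\gamma$ is $\lesssim R^{-s}\mu^+\{\zeta:|(\gamma q)(\zeta)|\leq1/(2R)\}$. This is $\lesssim R^{-s-1}F(\gamma q)$, and it vanishes unless $\gamma\in N(q)$.

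For \eqref{eq:backward}, note that $|q(\xi)|\lesssim1/R$ on $\gamma\Lambda^-$ for each $\gamma$ in the sum, by \eqref{eq:sing}. So there are $\lesssim R^\kappa f^-_{R/C}(q)$ terms. Also $f_R^-(\gamma^{-1}q)\lesssim R^{1+s}\mu^-\{\xi\in\gamma\Lambda^-:|q(\xi)|\lesssim R^{-2}\}$, and we sum over $\gamma$.

Let $0<\alpha<\kappa/160$. Call $q\in U_3$ \textbf{stable} if $F(q),G(q)\leq R^\alpha$ and
\[
|f_S^\pm(q)-f_R^\pm(q)|\leq R^{-2\alpha}\quad\text{for }S=R/C,\ R^2/C,\ R^2,\ CR^2.
\]
Call it \textbf{good} if it is stable, $F(q)\geq R^{-\alpha}$, and
\begin{gather}
\sum_{\gamma\in N(q),\ \gamma q\text{ not stable}}F(\gamma q)\leq R^\kappa F(q)/\log R,\label{eq:good1}\\
\#\{\gamma\in N(q):z_\gamma\in B(x,\Delta)\}\leq R^{\kappa+\alpha}\Delta^{\kappa/2}\quad\text{for all }x\text{ and }\Delta\geq1/R.\label{eq:good2}
\end{gather}

\begin{lemma}\label{lem:good}
There is $\beta=\beta(\alpha)>0$ such that, for large $R$, the points of $U_3$ that are not good have $m$-measure at most $R^{-\beta}$.
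\end{lemma}

\begin{proof}
By \eqref{eq:sob}, the set $E$ of points that are not stable has $|E|\lesssim R^{-\alpha}$. Also $m\{F<R^{-\alpha}\}\lesssim R^{-\alpha}$. By Markov's inequality, invariance of $dq$ and \eqref{eq:backward}, the set where \eqref{eq:good1} fails has $m$-measure
\[
\lesssim\log R\int_EF\,(f^-_{R/C}+f^-_{R^2/C})\,dq\lesssim|E|^{1-2/p}\log R.
\]
The set of $q\in U_3$ with $\gamma,\gamma'\in N(q)$ has volume $\lesssim R^{-2}/\max(|z_\gamma-z_{\gamma'}|,R^{-1})$, as one sees in the coordinates $(u,t)$. A ball of radius $\Delta\geq1/R$ contains $\lesssim(R\Delta)^s$ of the points $z_\gamma$. So the number of pairs in $N(q)$ with $|z_\gamma-z_{\gamma'}|\leq\Delta$ has integral $\lesssim R^{2\kappa}\Delta^\kappa$. Outside a set of volume $O(R^{-\alpha}\log R)$, this number is at most $R^{2\kappa+\alpha}\Delta^\kappa$ for every dyadic $\Delta\geq1/R$. Taking square roots gives \eqref{eq:good2}.
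\end{proof}

\subsection{Profiles}

An \textbf{$r$-cube} is a dyadic cube in $\R^4$ of side $2^{-\lfloor r\log_2R\rfloor}$. We write $[q]_r$ for the one containing $q$. Fix a large number $L$. The symbol $o(1)$ denotes a quantity that tends to zero as $R\to\infty$, uniformly in all measures and points and in $r\leq L$.

A finitely supported probability measure $\rho$ on $U_2$ is \textbf{uniform} if
\begin{itemize}
\item on its support, $F$ and $G$ are within a factor $2$ of constants $F_\rho\geq1/R$ and $G_\rho\geq1$;
\item for $0\leq r\leq L$, every $r$-cube of positive mass has mass $R^{-h(r)+o(1)}$, where $h$ is nondecreasing and $3$-Lipschitz, and $h(0)=0$.
\end{itemize}
Any finitely supported probability measure on $U_2$ becomes uniform after conditioning on a set of mass $R^{-o(1)}$. This is Bourgain's pigeonholing of the dyadic tree \cite[Section 2.2]{Sh}, with blocks of about $\sqrt{\log R}$ generations. The constant $3$ is the dimension of $X$.

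The \textbf{profile} $H$ and the \textbf{deficiency} $d$ of $\rho$ are
\[
H(r)=h(r)+\log_R(F_\rho G_\rho),\qquad d(r)=3r-H(r).
\]
Both are nondecreasing, and $H\geq-1$. We put
\[
\bar H(r)=\tfrac13\big(H(r-1)+H(r)+H(r+1)\big),\qquad\sigma(r)=H(r+1)-H(r).
\]

\begin{proposition}\label{prop:step}
For every $c_1>0$ there is $\eps>0$ such that, for every sufficiently small $\eta>0$, there is $\theta_0\in(0,1/2)$ for which the following holds when $R$ is large. Let $\rho$ be uniform with $d(7)\leq\theta_0$, and let a point $\xi(q)\in S^2$ be attached to each atom $q$. Then there is a probability measure $\omega$ on pairs $(q,\gamma)$ with $\gamma\in\cS_R$ and $|z_\gamma-\xi(q)|\geq R^{-1/2}$, such that
\[
\omega(q,\gamma)\leq R^{-\kappa/2}\rho(q).
\]
The law $\rho_*$ of $\gamma q$ is uniform and supported on $U_1$. For $8\leq r\leq L-1$ its profile satisfies
\begin{itemize}
\item[i)] $H_*(r)\geq\bar H(r)-\eta$;
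\item[ii)] $H_*(r)\geq\bar H(r)+\eps$ if $H(r+1-\sigma(r)/3)-H(r)\geq c_1$;
\item[iii)] $H_*(r)\geq H(r-\frac12)+\frac32-o(1)$ if $d(r+1)-d(r-1)\leq\kappa/10$.
\end{itemize}
Moreover, $F_{R^2}G_{R^2}\gtrsim F_RG_R$ on a set of $\rho$-mass at least $1/2$.
\end{proposition}

It is essential that iii) has no loss of size $\eta$. For ii) we use Bourgain's projection theorem \cite{Bo}, in the form proved by Shmerkin \cite[Theorem 1.7]{Sh}.

\begin{fact}\label{fact:B}
For every $c>0$ there is $\eps_1>0$ such that the following holds for large $R$. Let $Z\subset[0,1]^3$ be a union of dyadic cubes of side $1/R$ with $|Z\cap B(x,|Z|^{1/3})|\leq R^{-c}|Z|$ for all $x$. Let $w$ be a random unit vector with $\mathbb P(\dist(w,\Pi)\leq\Delta)\leq R^{\eps_1}\Delta^c$ for all planes $\Pi\ni0$ and all $\Delta\in[1/R,1]$. Then, with probability at least $1-R^{-\eps_1}$, for every $Z'\subset Z$ with $|Z'|\geq R^{-\eps_1}|Z|$ the set $w\cdot Z'$ meets at least $R^{\eps_1}(R^3|Z|)^{1/3}$ dyadic intervals of length $1/R$.
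\end{fact}

\subsection{The proof}

Take $\eps_1$ from Fact \ref{fact:B} for $c=\min(\kappa/4,c_1/2)$, and let $\eps=\eps_1/4$. Let $\eta\leq\eps$. Choose $\alpha$ much smaller than $\kappa\eta$, and then $\theta_0<\min(\beta(\alpha),1)/2$.

\textbf{1. Choice of children.} Call a $7$-cube $Q$ good if there is a good point $q_Q$ within $R^{-7}$ of it. For each atom $q$,
\[
\rho([q]_7)\leq R^{\theta_0+o(1)}m(B(q,R^{-7})).
\]
So by Lemma \ref{lem:good} the good cubes carry mass $1-o(1)$. This proves the last assertion of the proposition.

Let $Q$ be a good cube. By \eqref{eq:forward} and \eqref{eq:good1}, the sum of $F(\gamma q_Q)$ over those $\gamma\in N(q_Q)$ for which $\gamma q_Q$ is stable is $\gtrsim R^\kappa F(q_Q)$. Pigeonholing gives a number $F_Q\in[1/R,R^\alpha]$ and a set $\Gamma_Q$ of such $\gamma$ with
\[
F(\gamma q_Q)\asymp F_Q,\qquad\#\Gamma_Q=\Big\lceil\frac{R^\kappa F(q_Q)}{F_Q\log^2R}\Big\rceil\geq R^{\kappa-3\alpha}.
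\]
For $q\in Q\cap X$ and $\gamma\in\Gamma_Q$ we have $|\gamma q-\gamma q_Q|\lesssim R^{-6}$. In particular $\gamma q\in U_1$.

Define $\omega_0(q,\gamma)=\rho(q)/\#\Gamma_Q$ for $q$ in a good cube $Q$ and $\gamma\in\Gamma_Q$. By \eqref{eq:good2}, the pairs with $|z_\gamma-\xi(q)|<R^{-1/2}$ have mass $o(1)$. Discard them, and then condition on an event of mass $R^{-o(1)}$ that makes the law $\rho_*$ of $\gamma q$ uniform. This defines $\omega\leq R^{o(1)}\omega_0$, and the stated bound on $\omega$ follows.

Write $F_*,G_*$ for the constants of $\rho_*$. Only cubes with $F_Q\asymp F_*$ are used by $\omega$, and we restrict $\omega_0$ to them. For these cubes
\[
\#\Gamma_Q=R^{k+o(1)},\qquad\text{where }k=\kappa+\log_R(F_\rho/F_*).
\]

\textbf{2. Counting parents.} Let $\Ent$ denote Shannon entropy under $\omega$, in base $R$. Fix an $r$-cube containing an atom $q'$ of $\rho_*$. Since $q'$ is within $O(R^{-6})$ of a stable point, the right side of \eqref{eq:backward} at $q'$ is $\lesssim R^\kappa G_*$. If $\omega(q,\gamma)>0$ and $\gamma q$ lies in this cube, then $|\gamma^{-1}q'-q|\lesssim R^{-7}$. So $\gamma^{-1}q'\in U_3$ and $G(\gamma^{-1}q')\asymp G_\rho$. Thus there are $\lesssim R^\kappa G_*/G_\rho$ possible $\gamma$, and
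\[
\Ent(\gamma,[\gamma q]_r)\leq h_*(r)+\kappa+\log_R(G_*/G_\rho)+o(1).
\]
Equivalently,
\begin{equation}\label{eq:balance}
H_*(r)\geq\Ent(\gamma,[\gamma q]_r)-k+\log_R(F_\rho G_\rho)-o(1).
\end{equation}

\textbf{3. Local estimates.} Fix $y\geq7$, a $y$-cube inside one of our cubes $Q$, and an atom $q_1$ in it. Restrict $\rho$ to this $y$-cube and normalize. Apply $q\mapsto R^y(q-q_1)$, and project onto the tangent space $E=\{v:\langle v,q_1\rangle=0\}$. The projection moves points by $O(R^{-7})$. Call the resulting measure $\nu$.

Choose $v$ with law $\nu$ and, independently, $\gamma$ uniformly in $\Gamma_Q$. Let $z$ be the point of $C_{q_1}$ nearest to $z_\gamma$. Then $e_z\in E$, and $|z-z_\gamma|\lesssim1/R$ by \eqref{eq:sing}. The vectors $e_z$, $z\in C_{q_1}$, lie on a uniformly nondegenerate cone in $E$. Three of them with $\Delta$-separated points $z$ have determinant $\gtrsim\Delta^3$. For a unit functional $\varphi$ on $E$, the set $\{z:|\varphi(e_z)|\leq\Delta\}$ lies in two arcs of length $O(\Delta^{1/2})$. So \eqref{eq:good2} gives, for $\Delta\geq1/R$,
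\begin{equation}\label{eq:nonconc}
\mathbb P(z\in B(x,\Delta))\lesssim R^{4\alpha}\Delta^{\kappa/2},\qquad
\mathbb P(|\varphi(e_z)|\leq\Delta)\lesssim R^{4\alpha}\Delta^{\kappa/4}.
\end{equation}
For a large constant $C'$, the \emph{tube}, \emph{slab} and \emph{plank} through $v$ are the sets of $v'\in E$ defined respectively by
\[
\dist(v'-v,\R e_z)\leq C'/R,\qquad|\langle v'-v,e_z\rangle|\leq C'/R,\qquad|\gamma(v'-v)|\leq C'/R.
\]
Write $\sigma=\sigma(y)$. We claim that each of the following holds outside an event whose probability is at most a fixed negative power of $R$.
\begin{itemize}
\item[a)] The tube has $\nu$-mass at most $R^{-2\sigma/3+\eta/3}$, and the slab at most $R^{-\sigma/3+\eta/3}$.
\item[b)] If $H(y+1-\sigma/3)-H(y)\geq c_1$, the slab has mass at most $R^{-\sigma/3-2\eps}$.
\item[c)] If $d(y+2)-d(y)\leq\kappa/10$ and $u>0$ is fixed, the plank has mass at most $R^{-3+d(y+1/2)-d(y)+u}$.
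\end{itemize}

For a), let $A_z$ be the set of $v$ whose tube is too heavy, and let $P=\mathbb E\,\nu(A_z)$. The set $A_z$ is covered by $O(R^{2\sigma/3-\eta/3})$ parallel tubes. Suppose $z_1,z_2,z_3$ are $\Delta$-separated. The Loomis--Whitney inequality shows that $A_{z_1}\cap A_{z_2}\cap A_{z_3}$ meets $O(\Delta^{-3}R^{\sigma-\eta/2})$ cubes of side $1/R$. Each has mass at most $R^{-\sigma+o(1)}$. Taking the $z_i$ independent, we get from Jensen's inequality and \eqref{eq:nonconc}
\[
P^3\leq\mathbb E\,\nu(A_{z_1}\cap A_{z_2}\cap A_{z_3})\lesssim\Delta^{-3}R^{-\eta/2+o(1)}+R^{4\alpha}\Delta^{\kappa/2}.
\]
Now take $\Delta=R^{-\eta/12}$. For slabs the argument is the same: $O(R^{\sigma/3-\eta/3})$ slabs cover the heavy set, and three slabs with $\Delta$-separated $z_i$ have $O(\Delta^{-3})$ cubes in common.

For b), apply Fact \ref{fact:B}, after a bounded rescaling, to the union $Z$ of the cubes of side $1/R$ that meet the support of $\nu$. There are $R^{\sigma+o(1)}$ of them. A ball of radius $|Z|^{1/3}=R^{\sigma/3-1+o(1)}$ meets a proportion at most $R^{-c_1+o(1)}$ of them. The hypothesis on directions follows from \eqref{eq:nonconc}, as $\langle\cdot,\cdot\rangle$ is uniformly nondegenerate on $E$. The points with heavy slabs are covered by $O(R^{\sigma/3+\eps_1/2})$ slabs. So for all nonexceptional $z$ they have mass at most $R^{-\eps_1+o(1)}$.

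For c), let $\Omega$ be the plank through $0$. It is an ellipsoid of volume $\asymp R^{-3}$, because $\gamma$ preserves $dq$ and both $q_1$ and $\gamma q_1$ lie in $U_2$. It contains a ball of radius $\asymp R^{-2}$. By \eqref{eq:J} it also contains a fixed multiple of $e_z$. Hence every $x$ in the polar ellipsoid $\Omega^\circ$ satisfies $|x|\lesssim R^2$ and $|x\cdot e_z|\lesssim1$. By \eqref{eq:nonconc}, a given $x$ with $|x|\geq R^{1/2}$ lies in $\Omega^\circ$ with probability $\lesssim R^{4\alpha-\kappa/8}$. We use the standard bounds
\[
\int\nu(v+\Omega)\,d\nu(v)\lesssim|\Omega|\int_{\Omega^\circ}|\hat\nu|^2,\qquad
\int_{|x|\leq S}|\hat\nu|^2\lesssim S^3\sup_v\nu(B(v,1/S)).
\]
They show that the expected mass of the plank is at most
\[
R^{-3+o(1)}\big(R^{d(y+1/2)-d(y)}+R^{4\alpha-\kappa/8+d(y+2)-d(y)}\big).
\]
The second term in the bracket is at most $1$, and the first is at least $1$. Markov's inequality gives c).

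\textbf{4. Conclusion.} Since $\omega\leq R^{o(1)}\omega_0$, the exceptional events in a)--c) have $\omega$-mass $o(1)$. These upper bounds on masses therefore give lower bounds on entropies under $\omega$.

Let $\pi$ be the position of $q$ in $\R^4/\R e_{z_\gamma}$ to precision $R^{-r}$. Let $\ell$ be the number $q(z_\gamma)$ to precision $R^{-r-1}$. By \eqref{eq:sing}, the pair $(\gamma,[\gamma q]_r)$ determines $([q]_{r-1},\pi,\ell)$ up to boundedly many choices. Likewise $(\gamma,[q]_r)$ determines $([q]_{r-1},\pi)$. Hence
\[
\Ent(\gamma,[\gamma q]_r)\geq\Ent(\gamma,[q]_{r-1},\pi)+\Ent(\ell\mid\gamma,[q]_r)-o(1).
\]
Using a) for tubes with $y=r-1$ and for slabs with $y=r$, we have
\begin{align*}
\Ent(\gamma,[q]_{r-1},\pi)&\geq k+h(r-1)+\tfrac23\sigma(r-1)-\eta/3-o(1),\\
\Ent(\gamma,[q]_r,\ell)&\geq k+h(r)+\tfrac13\sigma(r)-\eta/3-o(1).
\end{align*}
On the other hand, counting values gives $\Ent(\gamma,[q]_r)\leq k+h(r)+o(1)$. Together with \eqref{eq:balance} this proves i). Using b) for the slabs proves ii). Finally, c) with $y=r-1$ gives
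\[
\Ent(\gamma,[q]_{r-1},[\gamma q]_r)\geq k+h(r-\tfrac12)+\tfrac32-u-o(1).
\]
Removing $[q]_{r-1}$ costs $o(1)$, and $u>0$ is arbitrary. So \eqref{eq:balance} gives iii). \qed

\section{Many steps of renormalization}

\subsection{Condition S}

We fix constants in the following order. Let
\[
k_0=\lceil42/\kappa\rceil,\qquad K=k_0+22,\qquad c=1/(12K)<\kappa/80.
\]
Take $\eps$ from Proposition \ref{prop:step} for $c_1=c^2/48$, and put
\[
a=\min(\eps/2,\,c^2/600),\qquad W=2/(ca),\qquad D=\lceil3W\rceil+30,
\]
\[
T_1=k_0D,\qquad T=T_1+\lceil(K+10)D/a\rceil,\qquad L=KD+T.
\]
Note that $4caT\leq D$. Finally choose a sufficiently small $\eta\leq ca/2$, and the corresponding $\theta_0$.

\begin{definition}
A finitely supported probability measure $\rho$ on $U_2$ satisfies \textbf{Condition S($R,\theta$)} if for every atom $q$
\[
\rho(B(q,R^{-D}))\leq R^{\theta-3D}F_R(q)G_R(q).
\]
\end{definition}

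The condition is robust. If we move mass within $U_2$ by at most $3R^{-D}$, possibly splitting atoms, or condition on a set of mass at least $1/2$, then $\theta$ increases by $o(1)$.

\begin{lemma}\label{lem:start}
For $\theta>0$ and large $R$, some measure on $\cC\cap U_1$ satisfies S($R,\theta$).
\end{lemma}

\begin{proof}
The $L^2$ limit of $f_S^+$ vanishes outside $\cC$. It is nonzero on $U_1$, since $\int_{U_1}f_S^+\gtrsim1$ by Fubini's theorem. So $F_R\gtrsim1$ on a subset of $\cC\cap U_1$ of volume $\gtrsim1$. Give equal masses to the points of a maximal $R^{-D}$-separated subset of it.
\end{proof}

Conversely, a measure with small $\theta$ generates a dense set. We call a set \textbf{$\lambda$-dense} if it comes within $\lambda$ of every point of $\cC\cap U_1$.

\begin{lemma}\label{lem:dense}
For every $\lambda>0$ there is $\theta_1>0$ such that, for large $R$ and every $\rho$ satisfying S($R,\theta_1$), the set $\{gq:\rho(q)>0,\ g\in\Gamma,\ \|g\|\leq R\}$ is $\lambda$-dense.
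\end{lemma}

\begin{proof}
We first show that some $\iota>0$ has the following property. Let $q\in U_2$ and $\Delta\leq1$, with $|q(\zeta)|\leq\iota\Delta$ for some $\zeta\in\Lambda^+$. Suppose a set $A\subset X$ comes within $\iota\Delta$ of every point of $X\cap B(q,\Delta)$. Then the union of the sets $gA$, over $g\in\Gamma$ with $\|g\|\leq1/(\iota\Delta)$, is $\lambda$-dense.

Suppose there are counterexamples with $\iota\to0$. Put $S=\iota^{-1/2}/\Delta$ and take $\gamma\in\cS_S$ with $\zeta\in\gamma^{-1}\Lambda^+$. By \eqref{eq:bounded}, $\gamma q$ is bounded. By \eqref{eq:sing}, $C_{\gamma q}$ has a point $\xi$ within $O(1/S)$ of $z_{\gamma^{-1}}$, and then $|\gamma^{-1}e_\xi|\lesssim1/S$. For fixed $t$, the point $q+t\gamma^{-1}e_\xi$ eventually lies in $X\cap B(q,\Delta)$. So $\gamma A$ comes within $O(\iota^{1/2})$ of $\gamma q+te_\xi$. Along a subsequence these pencils converge to a pencil at a point of $\Lambda$. By Lemma \ref{lem:pencil}, finitely many $\Gamma$-images of its points form a $\lambda/2$-dense set. This is a contradiction.

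Now let $A$ be the set of atoms with $F\geq R^{-u}$ and $FG\leq R^u$, for a small $u>0$. By \eqref{eq:sob}, the other atoms have total mass $\lesssim R^{\theta_1}(R^{-u}+R^{-u(p/2-1)})$. This is $o(1)$ if $\theta_1$ is much smaller than $u$. Condition S then shows that $\gtrsim R^{3/2-2u}$ balls of radius $R^{-1/2}$ are needed to cover $A$. Each $q\in A$ has $f^+_R(q)>0$, so $|q(\zeta)|\lesssim1/R$ for some $\zeta\in\Lambda^+$.

If the first paragraph applies to some $q\in A$ and $\Delta\in[R^{-1/2},1]$, we are done. If not, $A$ is porous with constant $\iota$ at all these scales. The usual subdivision argument then covers $A$ by $O(R^{3/2-u_0})$ balls of radius $R^{-1/2}$, where $u_0=u_0(\iota)>0$. This is impossible if $u<u_0/2$.
\end{proof}

\subsection{Squaring the scale}

Given $q\in X$ and $\xi\in S^2$, call $g\in\Gamma$ a \textbf{return} of $(q,\xi)$ if
\[
\|g\|\leq R^{3T},\qquad|gq-q|\leq R^{-21D},\qquad J_g(\xi)\geq4.
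\]

\begin{proposition}\label{prop:square}
Let $0\leq\theta\leq\theta_0/2$ and let $R$ be large. Let $\rho$ satisfy S($R,\theta$), with a point $\xi(q)$ attached to each atom. Assume that one of the following holds:
\begin{itemize}
\item[A)] every ball of radius $R^{-21D}$ has mass at most $R^{-19D}$;
\item[B)] no pair $(q,\xi(q))$ has a return.
\end{itemize}
Then some measure on $U_1$ satisfies S($R^2,\theta/2+o(1)$) and has all its atoms of the form $\gamma q$, where $\rho(q)>0$, $\gamma\in\Gamma$, $\|\gamma\|\leq R^{3T}$ and $J_\gamma(\xi(q))\geq R^3$.
\end{proposition}

\begin{proof}
Condition $\rho$ to get a uniform measure $\rho_0$. We apply Proposition \ref{prop:step} repeatedly to obtain $\rho_1,\dots,\rho_T$, with profiles $H_n$ and deficiencies $d_n$. The first application uses the given points $\xi(q)$, and the later ones use arbitrary points. We verify below that the hypothesis $d_n(7)\leq\theta_0$ persists. Let $\zeta=o(1)$ be positive and large enough to bound the error in iii) and to give $d_0(D)\leq\theta+\zeta$.

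\textbf{1. Two barriers.} Consider the following affine functions of $r\in\R$:
\begin{gather*}
l_1=3r-\theta-\zeta(n+1),\qquad l_2=r-KD-1+a(n-T_1),\\
l_3=10D-4can,\qquad l_4=2D-4can.
\end{gather*}
Let $b^0_n(r)$ and $b^1_n(r)$ be the averages over $[r-W,r+W]$ of $\min(l_1,l_4)$ and of $\min(l_1,l_2,l_3)$, respectively. By concavity, each average lies below the corresponding minimum. Let $b_n$ be either barrier. We claim that
\begin{equation}\label{eq:barrier}
H_n\geq b_n\text{ on }[0,L-n]\quad\Longrightarrow\quad H_{n+1}\geq b_{n+1}\text{ on }[8,L-n-1].
\end{equation}

Fix $r$. Each line satisfies $l(r,n+1)\leq l(r-\frac12,n)+\frac32-\zeta$, hence so does the barrier. Thus iii) gives the claim when $d_n(r+1)-d_n(r-1)\leq\kappa/10$. Assume from now on that this inequality fails.

Let $p_3,p_1,p_0$ be the proportions of $[r-W,r+W]$ on which the minimum has slope $3,1,0$. Then $b_n'(r)=3p_3+p_1$ and
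\[
b_{n+1}(r)\leq b_n(r)+ap_1-4cap_0\leq b_n(r)+a.
\]
Also $|b_n''|\leq3/(2W)\leq c/2$. In particular the three-point average satisfies $\bar b_n(r)-\eta\geq b_n(r)-ca$. There are three cases.

\emph{Case $b_n'(r)\leq c$.} Here $p_1\leq c$ and $p_0\geq1/2$. So $b_{n+1}(r)\leq b_n(r)-ca$, and i) suffices.

\emph{Case $b_n'(r)\geq3-c$.} Here
\[
H_n(r-1)>H_n(r+1)-6+\kappa/10\geq b_n(r-1)-4c+\kappa/10.
\]
So i) gives $H_{n+1}(r)\geq b_n(r)+\kappa/60-ca\geq b_n(r)+a$.

\emph{Case $c<b_n'(r)<3-c$.} If $H_n-b_n\geq c_1$ at $r$ or at $r+1$, then i) gives $H_{n+1}(r)\geq b_n(r)+c_1/3-ca\geq b_n(r)+a$. Otherwise $\sigma=H_n(r+1)-H_n(r)\leq3-c/4$, and
\[
H_n(r+1-\sigma/3)-H_n(r)\geq\frac c2\cdot\frac c{12}-c_1=c_1.
\]
Then ii) gives $H_{n+1}(r)\geq b_n(r)+\eps-ca\geq b_n(r)+a$. This proves \eqref{eq:barrier}.

\textbf{2. Survival.} We have $H_0\geq l_1$ on $[0,D]$ and $H_0\geq2D$ beyond $D$. So $H_0\geq b^0_0$. For $n\leq T$ we have $l_4\geq D$, and therefore $b^0_n(8)=l_1(8,n)$. As $d_n$ is nondecreasing, the inequality $H_n(8)\geq b_n^0(8)$ implies $H_n\geq l_1$ on $[0,8]$. This gives $d_n(7)\leq\theta_0$, and it supplies the range $[0,8]$ missing from \eqref{eq:barrier}, for both barriers. By induction, all $T$ steps can be made.

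If $\gamma=\gamma_n\cdots\gamma_1$ is a product of successive steps starting at $q$, then $\|\gamma\|\asymp R^n$ and $|z_\gamma-z_{\gamma_1}|\lesssim1/R$ by Lemma \ref{lem:semi}. So \eqref{eq:J} gives
\begin{equation}\label{eq:away}
J_\gamma(\xi(q))\gtrsim R^{n-1}.
\end{equation}

\textbf{3. Entropy at a fine scale.} We show that $H_n(KD)\geq10D$ for some $n\leq T_1$. Under A) this holds for $n=0$.

Assume B). Let $\gamma,\gamma'$ be products of $T_1$ steps that start at the same atom $q$ and end in the same $KD$-cube. Then $g=\gamma^{-1}\gamma'$ satisfies $\|g\|\leq R^{3T}$ and $|gq-q|\lesssim R^{T_1-KD}=R^{-22D}$. It is not a return. So, with $\xi=\xi(q)$, \eqref{eq:J} and \eqref{eq:away} give
\[
4>J_g(\xi)=J_{\gamma^{-1}}(\gamma'\xi)\,J_{\gamma'}(\xi)\gtrsim R^{2T_1-1}|\gamma'\xi-z_{\gamma^{-1}}|^2.
\]
For fixed $\gamma'$, the set $\gamma\Lambda^-$ must therefore lie in a fixed ball of radius $O(R^{1/2-T_1})$. By Lemma \ref{lem:semi} ii), only $O(R^{s/2})$ sequences of steps are possible. Iterating the bound $\omega\leq R^{-\kappa/2}\rho$, we see that each contributes at most $R^{-\kappa T_1/2}\rho_0(q)$ to $\rho_{T_1}$. Summing over $q$, every $KD$-cube has $\rho_{T_1}$-mass at most $R^{1-21D}$. So the assertion holds for $n=T_1$.

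\textbf{4. Conclusion.} At that time $n$ we have $H_n\geq-1\geq l_2$ on $[0,KD]$ and $H_n\geq l_3$ beyond $KD$. So $H_n\geq b^1_n$, and hence $H_T\geq b^1_T$ on $[0,KD]$. At time $T$, on $[2D-W,2D+W]$, we have $l_1\leq9D\leq\min(l_2,l_3)$. Therefore $d_T(2D)\leq\theta+o(1)$, that is,
\[
\rho_T(B(q,R^{-2D}))\leq R^{\theta+o(1)-6D}F_R(q)G_R(q)
\]
at all atoms. Condition $\rho_T$ on the set given by the last assertion of Proposition \ref{prop:step}. The result satisfies S($R^2,\theta/2+o(1)$). Its atoms have the required form by \eqref{eq:away}.
\end{proof}

\section{Nonlinear projections, proof of Theorem \ref{thm:main}}

\subsection{Almost round curves}

Let $V$ and $\Phi$ be as in the theorem. Define the \textbf{height} of $\gamma\in\Gamma$ by
\[
\tau(\gamma)=\|\gamma\|\dist(z_\gamma,S^2\setminus V).
\]

\begin{lemma}\label{lem:round}
Given $M\geq1$ and $\iota>0$, there are $\tau_0$ and a $C^1$ neighbourhood $\mathcal U$ of $\Phi$ such that the following holds whenever $\tau(\gamma)\geq\tau_0$.
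\begin{itemize}
\item[i)] If $\Sigma$ is a nonempty level set of some $\Psi\in\mathcal U$, then $\gamma\Sigma$ is within Hausdorff distance $\iota$ of a circle or a point.
\item[ii)] If $\|g\|\leq M$, then $\tau(g\gamma)\geq\frac12J_g(z_{\gamma^{-1}})\,\tau(\gamma)$.
\end{itemize}
\end{lemma}

\begin{proof}
Use stereographic coordinates with $z_\gamma$ at $0$ in the domain and $z_{\gamma^{-1}}$ at $\infty$ in the range, chosen so that $\gamma$ is $w\mapsto\|\gamma\|w$. Let $\tau(\gamma_j)\to\infty$ and $\Psi_j\to\Phi$ in $C^1$. Along a subsequence, the functions
\begin{equation}\label{eq:blowup}
w\mapsto\|\gamma_j\|\big(\Psi_j(w/\|\gamma_j\|)-\Psi_j(0)\big)
\end{equation}
converge in $C^1$ on compact subsets of $\mathbb C$ to a nonzero linear function. So every Hausdorff limit in $S^2$ of their level sets is a circle through $\infty$, or is $\{\infty\}$. This proves i).

For ii), note that $2\gamma o/\|\gamma\|-e_{z_{\gamma^{-1}}}\to0$ as $\|\gamma\|\to\infty$. Hence $\|g\gamma\|/\|\gamma\|-J_g(z_{\gamma^{-1}})\to0$, uniformly for $\|g\|\leq M$. Also $|z_{g\gamma}-z_\gamma|\leq C(M)/\|\gamma\|$.
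\end{proof}

\subsection{The proof}

Suppose the theorem is false. Then for every $t$ there are $\Psi$ arbitrarily close to $\Phi$ whose level set $\{\Psi=t\}$ misses $\Lambda$.

\textbf{1. Constants.} We work at scales $R_j=R_0^{2^j}$. Each passage from $R_j$ to $R_{j+1}$ uses Proposition \ref{prop:square} once and the robustness of Condition S a bounded number of times. So it replaces $\theta$ by $\theta/2+o(1)$. Fix $R_0$ so large that Lemma \ref{lem:start} applies with $\theta=\theta_0/10$, and that the parameters obtained from this start stay below $\theta_0/4$. They tend to zero as $j\to\infty$.

Put $\lambda=R_0^{-D}$. Choose $j_*\geq1$ so large that Lemma \ref{lem:dense}, with $\lambda/2$ in place of $\lambda$, applies at scale $R_{j_*}$ with the parameter reached there. Let $M=R_{j_*}^{3T}$, and let $\iota$ be much smaller than $M^{-1}R_{j_*}^{-21D}$. Take $\tau_0$ and $\mathcal U$ from Lemma \ref{lem:round}, and put $\tau_1=2M\tau_0$.

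\textbf{2. Nodes.} Let $\mathcal F$ be a finite family of level sets of functions in $\mathcal U$, all disjoint from $\Lambda$. A \textbf{node} is a triple $(\Sigma,\gamma,q)\in\mathcal F\times\Gamma\times U_2$ such that $\gamma\Sigma$ is within Hausdorff distance $\iota$ of $C_q$. Its position is $q$, its height is $\tau(\gamma)$, and its attached point is $\xi=z_{\gamma^{-1}}$. Let $Y_\tau$ be the set of positions of nodes of height at least $\tau$.

\emph{Heights are bounded.} As $\|\gamma\|\to\infty$, the point $z_\gamma$ approaches $\Lambda$, so it stays away from the compact sets $\Sigma\in\mathcal F$. Then the diameter of $\gamma\Sigma$ tends to zero, by \eqref{eq:J}. So only finitely many $\gamma$ occur in nodes.

\emph{Nodes can be moved.} Take a node of height $\tau\geq\tau_1$, and $g\in\Gamma$ with $\|g\|\leq M$ and $gq\in U_{3/2}$. The set $g\gamma\Sigma$ is within $M\iota$ of $C_{gq}$. By Lemma \ref{lem:round} there is a node $(\Sigma,g\gamma,q')$ with
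\begin{equation}\label{eq:move}
|q'-gq|\leq R_{j_*}^{-21D},\qquad\tau(g\gamma)\geq\tfrac12J_g(\xi)\,\tau.
\end{equation}

\emph{We can choose $\mathcal F$ so that $Y_{\tau_1}$ is $\lambda$-dense.} Take distinct $\gamma_j\in\Gamma$ such that $z_{\gamma_j}$ converges to a point of $\Lambda\cap{\rm int}\,V$. Pass to a subsequence along which the coordinate systems used in \eqref{eq:blowup} converge. In particular $z_{\gamma_j^{-1}}\to\xi\in\Lambda$. For $t\in\R$ choose $\Psi_j$ with $\|\Psi_j-\Phi\|_{C^1}\leq\|\gamma_j\|^{-2}$ such that
\[
\Sigma_j=\{\Psi_j=\Phi(z_{\gamma_j})+t/\|\gamma_j\|\}
\]
misses $\Lambda$. By \eqref{eq:blowup}, $\gamma_j\Sigma_j$ converges to a circle. As $t$ varies, these circles run through a whole pencil at $\xi$. For fixed $g\in\Gamma$ we have $\tau(g\gamma_j)\to\infty$. By Lemma \ref{lem:pencil} and compactness of $\cC\cap U_1$, finitely many choices of $t$, $g$ and $j$ give the required family.

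We now prove that, for $\tau\geq\tau_1$,
\begin{equation}\label{eq:cycle}
Y_\tau\text{ is $\lambda$-dense}\quad\Longrightarrow\quad Y_{2\tau}\text{ is $\lambda$-dense}.
\end{equation}
This contradicts the boundedness of heights and so proves the theorem.

\textbf{3. From one scale to the next.} Assume that $Y_\tau$ is $\lambda$-dense. By Lemma \ref{lem:start} and robustness, it carries a measure that satisfies Condition S at scale $R_0$. Suppose inductively that $\rho$ is such a measure on $Y_\tau$ at scale $R=R_j$, $j<j_*$, with all atoms within $\lambda$ of $U_1$.

For each atom $q$ choose a node of height at least $\tau$ with position $q$. If its position and attached point have a return, move the node by that return, and repeat. Stop when there is no return, or when the position leaves $B(q,R^{-D})$. By \eqref{eq:move}, each move at least doubles the height, so the procedure stops. Each move changes the position by at most $2R^{-21D}$.

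Suppose first that at least half of the mass stops at nodes without returns. Transfer that mass to the final positions and normalize. The new measure satisfies B) of Proposition \ref{prop:square}, with the attached points of the final nodes.

Otherwise, at least half of the mass belongs to atoms whose chain leaves $B(q,R^{-D})$. Each such chain contains $\gtrsim R^{20D}$ positions that are $3R^{-21D}$-separated. Divide the mass of $q$ equally among them and normalize. The new measure satisfies A).

In both cases mass has moved by at most $2R^{-D}$ and remains in $Y_\tau$. Keep one of the nodes just constructed for each atom, and apply Proposition \ref{prop:square}. Replace each resulting atom $\gamma q$ by the position of the node moved by $\gamma$. By \eqref{eq:move} we obtain a measure that satisfies Condition S at scale $R_{j+1}$, is carried by $Y_{R_j^3\tau/2}$, and has all atoms within $\lambda$ of $U_1$. This completes the induction.

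\textbf{4. Closing the cycle.} Apply Lemma \ref{lem:dense} to the measure obtained at scale $R_{j_*}$. The images of its atoms under elements of norm at most $R_{j_*}=R_{j_*-1}^2$ form a $\lambda/2$-dense set. Move the corresponding nodes by these elements. By \eqref{eq:move} the new positions are $\lambda$-dense. Since $J_g\geq1/\|g\|$, the new heights are at least $R_{j_*-1}\tau/4\geq2\tau$. This proves \eqref{eq:cycle}, and Theorem \ref{thm:main}. \qed

\subsection{Orthogonal, radial and co-radial projections}

Let $\Phi$ be an orthogonal projection, a branch of ${\rm Proj}_t$, or ${\rm CProj}_t$. Take a small disc $V$ centred at a point of $\Lambda\setminus\{t,\infty\}$. Then $\Phi$ has no critical points on $V$. Applying Theorem \ref{thm:main} to the perturbations $\Phi+{\rm const}$ gives an interval in $\Phi(\Lambda\cap V)$. This proves Theorem \ref{thm:proj}.

For Theorem \ref{thm:circles}, let $q\in\cC$. Apply Theorem \ref{thm:main} to $\Phi(\xi)=q(\xi)$ on a small disc centred at a point of $C_q\cap\Lambda$. It gives a small $t$ such that all circles near $\{\xi:q(\xi)=t\}$ meet $\Lambda$. Shrinking the disc shows that $q$ is a limit of interior points of $\cC$. Since $\cC$ is closed, the theorem follows.

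\end{document}
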